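\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\F}{\mathbb F}
\newcommand{\K}{\mathbb K}
\newcommand{\E}{\mathbb E}
\newcommand{\bbP}{\mathbb P}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cR}{\mathcal R}
\newcommand{\cE}{\mathcal E}
\newcommand{\I}{\mathcal I}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ent}{H}
\DeclareMathOperator{\MI}{MI}
\DeclareMathOperator{\core}{core}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\df}{def}

\begin{document}

\title[Doubly transitive codes]{Block decoding of doubly transitive codes on the erasure channel}
\author{Claude}
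\date{Autonomous unpublished manuscript}

\begin{abstract}
Kudekar, Kumar, Mondelli, Pfister, \c{S}a\c{s}o\u{g}lu and Urbanke showed that
doubly transitive binary linear codes achieve the capacity of the erasure channel
when performance is measured bit by bit. We prove that all such codes achieve it
for the whole block as well, with a failure probability smaller than any power of
the length. The statement appears to be new even for quadratic residue codes.
We study the entropy of nested random subsystems, as Buzzi and Zambotti did for
neural complexity. We find that a gap between the bit and block thresholds would
make the code locally repairable once a small set of coordinates is deleted. We then
exclude this, using a Pl\"unnecke-type inequality and the classification of doubly
transitive groups. It also follows that the minimum distance of these codes, at rates
bounded away from one, exceeds every power of the logarithm of the length.
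\end{abstract}

\maketitle

\section{Introduction}

\subsection{Bits and blocks}
A code of rate $R$ cannot be decoded once more than a fraction $1-R$ of its
coordinates is erased. Random linear codes reach this limit. It was a surprise when
Kudekar, Kumar, Mondelli, Pfister, \c{S}a\c{s}o\u{g}lu and Urbanke \cite{KKMPSU}
found that symmetry is enough. If the automorphism group of a linear code of length
$N$ is doubly transitive, and coordinates are erased independently with probability
$p\le 1-R-\eps$, then a given bit is lost with probability $O(N^{-c\eps})$.

This leaves room for $N^{1-c\eps}$ lost bits, whereas Shannon's notion of capacity
asks that none be lost. In \cite{KKMPSU} the stronger conclusion is reached in two
situations. One is a minimum distance $N^{1-o(1)}$, which covers BCH codes. The other
is a group large enough for the theorem of Bourgain and Kalai \cite{BK}, which covers
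Reed--Muller codes. Pfister, Sprumont and Z\'emor \cite{PSZ}, building on Tillich and
Z\'emor \cite{TZ}, gave a third route through the support sizes of small subcodes, and
applied it to Reed--Muller codes. They ask whether \emph{every} doubly transitive code
achieves capacity under block decoding. As far as we know, the question was open even
for quadratic residue codes and for general affine-invariant codes. We refer to
\cite{PR} for a recent account of symmetry and capacity.

In this paper we answer the question positively for binary codes, with no assumption
on the distance, on subcodes or on the size of the group.

\subsection{Random subsystems}
Let $I$ be a set with $N$ elements. A {\bf code} is a linear subspace
$C\subset\F_2^I$, and its rate is $R:=\dim C/N$. We identify a word with its support.
The code is {\bf (doubly) transitive} if it is invariant under a (doubly) transitive
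group of permutations of $I$. For $S\subset I$ we put
\[
C(S):=\{c\in C: c\subset S\},\qquad \core(S):=\bigcup_{c\in C(S)}c .
\]
When $S$ is erased, the bits which cannot be recovered are those of $\core(S)$.

Our point of view resembles that in the work of Buzzi and Zambotti \cite{BZ} on the neural
complexity of Tononi, Sporns and Edelman \cite{TSE}. They show that the exchangeable
and weakly additive averages of mutual information over the subsystems of a random
vector, called \emph{intricacies}, all come from one construction. One attaches
independent uniform variables $Y_i\in[0,1]$ to the coordinates and cuts them at a random
level. Neural complexity is the case of a uniformly distributed level. Similarly, we set
\begin{equation}\label{eq:Z}
\cZ_p:=\{i\in I: Y_i<p\},\qquad p\in[0,1].
\end{equation}
If $X$ is uniform on $C$, then $\Ent(X\,|\,X_{I\setminus S})=\dim C(S)\log2$. So erasure
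decoding is the study of the subsystems of $X$ along the increasing family \eqref{eq:Z}.

\begin{definition}\label{def:main}
The {\bf block failure probability} of a code $C$ is
\[
P_B(p):=\bbP\big(C(\cZ_p)\ne\{0\}\big).
\]
If $C$ is transitive, its {\bf extrinsic erasure probability} is
$h(p):=\bbP(i\in\core(\cZ_p\cup\{i\}))$, which does not depend on $i$.
For $A\subset I$ and $w\ge1$, the {\bf locally repairable set} is
\[
\Gamma_w(C,A):=\{y\in I\setminus A:\ \text{some }c\in C\text{ has }y\in c
\text{ and }|c\setminus A|\le w\}.
\]
For each $y\in\Gamma_w(C,A)$ we fix such a word $c_y$ and write $f_y:=c_y\setminus A$.
\end{definition}

Thus $y\in\Gamma_w(C,A)$ when $y$ lies in a short word of the code punctured at $A$.
Equivalently, a symbol of the dual code at $y$ can be computed from the symbols in $A$
and fewer than $w$ others.

We use the family \eqref{eq:Z} twice. Averaging over a uniform level gives the
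location of the bit threshold; this is the area theorem of coding theory \cite{AKB}.
Comparing three levels of the same variables $Y_i$ then tells us what a code must look
like if its block threshold is lower.

\subsection{Main results}
Logarithms are natural unless a base is shown. We write
\[
w_N:=\exp\big((\log N)^{1/7}\big),
\]
which grows faster than every power of $\log N$ and more slowly than every power of $N$.

\begin{theorem}\label{thm:main}
For every $\eps>0$ there is $N_0$ with the following property. If $C$ is a doubly
transitive code of length $N\ge N_0$ and rate $R$, then
\[
P_B(p)\le e^{-w_N},\qquad 0\le p\le 1-R-\eps .
\]
In particular, every sequence of doubly transitive binary linear codes with lengths
tending to infinity and rates tending to $R\in\,]0,1[$ achieves the capacity of the
erasure channel under block-MAP decoding.
\end{theorem}

The probabilistic half of the proof, Proposition \ref{prop:local}, holds for all
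transitive codes. It says that if $P_B$ is not tiny, then most coordinates are locally
repairable, with $A$ the core of a slightly larger random set. That core is small by the
theorem of \cite{KKMPSU}. The algebraic half is the following deterministic statement.

\begin{theorem}\label{thm:repair}
For all $\kappa,\delta\in\,]0,1[$ there is $N_0$ with the following property. If $C$ is a
doubly transitive code of length $N\ge N_0$ and rate at most $1-\kappa$, then
\[
|\Gamma_w(C,A)|\le N/4\qquad\text{whenever } |A|\le N^{1-\delta}\text{ and } w\le w_N^2 .
\]
\end{theorem}

Its proof uses the classification of doubly transitive groups, and hence that of the
finite simple groups. The classification is not needed when the group is known to
contain $AGL_1(2^m)$ or $PSL_2(r)$, that is, for the two families mentioned above.

We record two consequences. The first improves the lower bound of order $\log N$ that
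the bit threshold gives for the minimum distance.

\begin{cor}\label{cor:dist}
Fix $\kappa>0$. For $N$ large, every nonzero word of a doubly transitive code of length
$N$ and rate at most $1-\kappa$ has weight greater than $w_N^2$.
\end{cor}

The second concerns the $p$-symmetric intricacy of \cite{BZ}, which is
$\I^p(X)=\E\,\MI(X_{\cZ_p},X_{I\setminus\cZ_p})$, the expectation being over $\cZ_p$.
It is at most $pN\log2$ for any system of $N$ bits. In \cite{BZ2} maximal intricacies are
approached within $o(N)$ by random constructions. For $p<1/2$, explicit codes approach
this one within $o(1)$.

\begin{cor}\label{cor:intr}
Fix $\eps>0$. Let $X$ be uniform on a doubly transitive code of large length $N$ and
rate $R$, and let $0<p\le\min\{R,1-R\}-\eps$. Then
\[
\I^p(X)\ge\big(p-2e^{-w_N}\big)N\log2 .
\]
\end{cor}

\subsection{Further questions}
One would like a proof of Theorem \ref{thm:repair} which does not go through the list of
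groups. We do not know of one.

The exponent $1/7$ is surely not optimal. On the other hand, Example \ref{ex:lines} shows
that $w_N$ cannot be replaced by a fixed power of $N$.

Finally, we treat only the binary field and only erasures. Other alphabets, and block
decoding on noisy channels, are not addressed here.

\subsection{Organization of the paper}
Sec.~\ref{sec:basic} contains three basic lemmas and some examples. In
Sec.~\ref{sec:prob} we pass from block failure to local repair, and deduce Theorem
\ref{thm:main} and the corollaries from Theorem \ref{thm:repair}. Sec.~\ref{sec:sep} is
about interpolation with sparse polynomials. It is applied in Sec.~\ref{sec:aff} to groups
of affine type. Sec.~\ref{sec:other} handles the remaining groups and completes the proof
of Theorem \ref{thm:repair}. The Appendix states the results that we quote.

\section{Codes and their subsystems}\label{sec:basic}

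\subsection{Basic properties}
For a space $D$ of functions and a set $S$, we denote by $D|_S$ the space of
restrictions to $S$.

\begin{lemma}\label{lem:density}
Let $F$ be a field and let $D\subset F^I$ be a subspace invariant under a transitive
group. Then $\dim D|_S\ge|S|\dim D/N$ for all $S\subset I$. In particular, if $C$ is a
transitive code of rate $R$, then $\dim C(S)\le R|S|$.
\end{lemma}

\begin{proof}
Choose $J$ with $|J|=\dim D$ and $D|_J=F^J$. By averaging, some image $gJ$ meets $S$ in at
least $|S||J|/N$ points, and $D$ restricts onto all functions on $gJ\cap S$. For the last
claim, apply this to $C^\perp$ and use $\dim C(S)=|S|-\dim C^\perp|_S$.
\end{proof}

\begin{lemma}\label{lem:small}
For every code, $|\Gamma_w(C,A)|\le w\dim C$.
\end{lemma}

\begin{proof}
The words $f_y$ span a space of dimension at most $\dim C$. Choose a basis among them.
The union of its supports contains every $f_y$, hence every $y$.
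\end{proof}

The next lemma is the theorem of \cite{KKMPSU}. We include its short proof.

\begin{lemma}\label{lem:bit}
There is a universal $c_0>0$ such that, for every doubly transitive code and every
$0<\theta\le(1-R)/2$,
\[
h(1-R-2\theta)\le\theta^{-1}(N-1)^{-c_0\theta}.
\]
\end{lemma}

\begin{proof}
Let $X$ be uniform on $C$. Integrating over the level gives
\[
\log2\int_0^1h(p)\,dp=\sum_{S\subset I\setminus\{i\}}
\frac{1}{N\binom{N-1}{|S|}}\,\Ent(X_i\,|\,X_S).
\]
These are the weights of neural complexity on $I\setminus\{i\}$, see \cite{BZ}. They are
also the law of the set of predecessors of $i$ in a uniform ordering of $I$. Summing over
$i$ and using the chain rule, we get $\int_0^1h=R$.

As $h$ is nondecreasing, $h(1-R-\theta)\le R/(R+\theta)$. So $h/(1-h)\le1/\theta$ at
$p=1-R-\theta$. The event defining $h$ is increasing and invariant under the stabilizer of
$i$, which is transitive on $I\setminus\{i\}$. Theorem \ref{thm:FK} gives
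$h'\ge c_0h(1-h)\log(N-1)$, and we integrate this over an interval of length $\theta$.
\end{proof}

\subsection{Simple examples}
These examples are not used in the proofs.

\begin{example}[Transitivity is not enough]
Let $C$ be a direct sum of $N/n$ copies of a Reed--Muller code of length
$n\asymp\log\log N$ and rate close to $R$. It is transitive, and $h(p)\to0$ for
$p<1-R$. But $P_B(p)\ge1-(1-p^n)^{N/n}\to1$ for every $p>0$. Here
$\Gamma_n(C,\emptyset)=I$. \hfill$\square$
\end{example}

\begin{example}[Quadratic residue codes]
For a prime $r\equiv\pm1\pmod 8$, the extended quadratic residue code has length $r+1$ and
rate $1/2$, and is invariant under $PSL_2(r)$. The square root bound gives a minimum distance
$d\ge\sqrt r$, see \cite[Ch.~16]{MS}. The elementary inequality $P_B\le Nh/d$, with
Lemma \ref{lem:bit}, gives nothing near $p=1/2$. By Theorem \ref{thm:main}, the block
threshold is $1/2$. \hfill$\square$
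\end{example}

\begin{example}[Small distance]\label{ex:lines}
Fix $a\ge2$ and let $r$ be a large power of $2$. The lines of $\F_r^a$ span a binary code
whose rate tends to $0$ as $r\to\infty$, see \cite{GKS}. Adding a Reed--Muller code, we get
doubly transitive codes of any limiting rate which contain words of weight $N^{1/a}$. For
them $P_B(p)\ge p^{N^{1/a}}$. \hfill$\square$
\end{example}

\section{From block failure to local repair}\label{sec:prob}

In this section we prove the following proposition, and then reduce all our results to
Theorem \ref{thm:repair}.

\begin{prop}\label{prop:local}
Let $C$ be a transitive code of length $N\ge4$. Let $p,\theta>0$ with $p+2\theta\le1$, and
suppose that $P_B(p)\ge Ne^{-L}$. Put $w:=9\,\theta^{-2}L\log N$. Then there is
$A\subset I$ such that
\[
|A|\le16N\,h(p+2\theta),\qquad |\Gamma_w(C,A)|\ge\tfrac34N-|A| .
\]
\end{prop}

\subsection{Two comparisons between levels}
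The first lemma says that an event which is not too unlikely at level $p$ nearly occurs at
level $p+\theta$. The proof is Marton's coupling \cite{Marton}, run with the variables $Y_i$.

\begin{lemma}\label{lem:marton}
Let $\cE$ be a family of subsets of $I$ with $\bbP(\cZ_p\in\cE)\ge e^{-L}$. Then
\[
\E\min_{S\in\cE}|S\setminus\cZ_{p+\theta}|\le\frac{L}{8\theta}.
\]
\end{lemma}

\begin{proof}
Let $\nu$ be the law of $\cZ_p$ conditioned on $\cE$. Order $I$ and build a set $S$ with law
$\nu$ one coordinate at a time. Let $\pi_i$ be the $\nu$-probability of $i\in S$ given the
earlier decisions, and put $i$ in $S$ when $Y_i<\pi_i$. Write $d(\cdot\|\cdot)$ for the binary
relative entropy. Given the past, the probability that $i\in S\setminus\cZ_{p+\theta}$ is
\[
(\pi_i-p-\theta)_+\le\frac{(\pi_i-p)^2}{4\theta}\le\frac{d(\pi_i\|p)}{8\theta},
\]
by Pinsker's inequality. By the chain rule, $\sum_i\E\,d(\pi_i\|p)$ is the relative entropy of
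$\nu$ with respect to the law of $\cZ_p$. This equals $-\log\bbP(\cZ_p\in\cE)\le L$.
\end{proof}

The second lemma says that a word which nearly fits in the random set at one level nearly
fits in the \emph{core} at the next. This is where linearity is used.

\begin{lemma}\label{lem:absorb}
Let $k\ge1$, $M:=8\theta^{-1}k\log N$ and $A:=\core(\cZ_{p+2\theta})$. With probability at
least $15/16$, every $c\in C$ with $|c\setminus\cZ_{p+\theta}|\le k$ satisfies
$|c\setminus A|\le k+M$.
\end{lemma}

\begin{proof}
Condition on $S:=\cZ_{p+2\theta}$. The set $\cZ_{p+\theta}$ is obtained by deleting the
elements of $S$ independently, each with probability at least $\theta$.

Two codewords which agree outside $S$ differ by an element of $C(S)$, so they agree outside
$A$. Hence, as $c$ ranges over the codewords with $|c\setminus S|\le k$, the set
$J_c:=c\cap(S\setminus A)$ takes at most $(N+1)^k$ values.

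Suppose that $|c\setminus\cZ_{p+\theta}|\le k$ and $|c\setminus A|>k+M$. Then
$|c\setminus S|\le k$ and $|J_c|>M$, and at most $k$ elements of $J_c$ are deleted. For a
fixed set with more than $M$ elements, of which a random number $\xi$ is deleted,
\[
\bbP(\xi\le k)\le2^k\,\E\,2^{-\xi}\le2^k(1-\theta/2)^M\le2^kN^{-4k}.
\]
The total probability is at most $(2N+2)^kN^{-4k}\le N^{-2}\le1/16$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:local}]
By transitivity, $\bbP(y\in\core(\cZ_p))\ge P_B(p)/N\ge e^{-L}$ for every $y\in I$. Note that
$L\ge\log N>1$, and put $k:=L/\theta$. Call $y$ \emph{good} if some codeword $c\ni y$ has
$|c\setminus\cZ_{p+\theta}|\le k$. Apply Lemma \ref{lem:marton} to $\cE=\{S:y\in\core(S)\}$.
By Markov's inequality, $y$ is good with probability at least $7/8$.

Let $A:=\core(\cZ_{p+2\theta})$. Since $\E|A|\le Nh(p+2\theta)$, the bound
$|A|\le16Nh(p+2\theta)$ holds with probability at least $15/16$. This bound and the conclusion
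of Lemma \ref{lem:absorb} hold together with probability at least $7/8$. So there is an
outcome where both hold and at least $\frac78N-\frac18N$ points are good. As $k+M\le w$, the
good points outside $A$ belong to $\Gamma_w(C,A)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main} and of the corollaries}
We assume Theorem \ref{thm:repair}. By monotonicity we may take $p=1-R-\eps>0$. Suppose that
$P_B(p)>e^{-w_N}$, and apply Proposition \ref{prop:local} with $\theta=\eps/4$ and
$L=w_N+\log N$. For $N$ large in terms of $\eps$, we have $w\le w_N^2$. Lemma \ref{lem:bit}
gives $|A|\le N^{1-\delta}$ with $\delta=\delta(\eps)>0$. Hence $|\Gamma_w(C,A)|>N/4$, which
contradicts Theorem \ref{thm:repair} with $\kappa=\eps$. This proves Theorem \ref{thm:main}.

If $C$ has a nonzero word of weight at most $w$, then $\Gamma_w(C,\emptyset)=I$ by
transitivity. This gives Corollary \ref{cor:dist}.

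Finally, for $X$ uniform on $C$,
\[
\MI(X_S,X_{I\setminus S})=\big(|S|-\dim C(S)-\dim C^\perp(S)\big)\log2 .
\]
Both $C$ and $C^\perp$ are doubly transitive. For $S=\cZ_p$, Theorem \ref{thm:main} bounds the
mean of each of the two dimensions by $Ne^{-w_N}$. This gives Corollary \ref{cor:intr}.
\hfill$\square$

\section{Separating points}\label{sec:sep}

Let $F$ be a field with $2^n$ elements. If $U,U'$ are spaces of $F$-valued functions, $UU'$
denotes the span of the pointwise products. Let $B_l$ be the span of the functions $1$ and
$x^{2^l}$ on $F$. For an integer $e\geq0$ whose binary digits equal to $1$ are at the
positions $l\in J$, we put
\[
U_e:=\prod_{l\in J}B_l,\qquad U_0:=\text{the constants}.
\]
Thus $U_e$ is spanned by the monomials $x^{e'}$, where $e'$ is obtained from $e$ by changing
some digits to $0$. Each $B_l$ is invariant under translations, and so is $U_e$. In this
section we show that, for most $e$, this space interpolates on a given small set.

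\begin{prop}\label{prop:sep}
Let $b\ge2$ and $k$ be integers with $30b^6\le k\le n$. Let $P\subset F$ with $|P|\le2^b$,
and let $y\in P$. If $e$ is uniform on $\{0,\dots,2^k-1\}$, then with probability at least
$1-\exp(-b)$ some $u\in U_e$ is nonzero at $y$ and vanishes on $P\setminus\{y\}$.
\end{prop}

A {\bf window} is a set of $b$ consecutive digit positions. If $J$ is a window with first
element $l_0$, then $\prod_{l\in J}B_l$ consists of the polynomials of degree less than $2^b$
in $x^{2^{l_0}}$. The map $x\mapsto x^{2^{l_0}}$ is injective, so
\begin{equation}\label{eq:window}
\Big(\prod_{l\in J}B_l\Big)\Big|_P=F^P .
\end{equation}
A random $e$ will not contain a whole window when $2^b$ is much larger than $k$. We shall see
that each window contains one position which does a definite share of the work.

\subsection{Growth in a window}
The next lemma is a linear Pl\"unnecke inequality. The argument is that of Petridis
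\cite{Petridis}; see Lecouvey \cite{Lecouvey} for inequalities of this kind for subspaces. The
support of a space of functions is the union of the supports of its elements.

\begin{lemma}\label{lem:plunnecke}
Let $Q\subset P$ and let $U\subset F^Q$ be a nonzero subspace. Suppose that every subspace
$X\subset U$ has $|\supp X|\ge2\dim X$. Then, for every window $J$,
\[
\sum_{l\in J}(\dim UB_l-\dim U)\ge\frac{\dim U}{2b},
\]
where $B_l$ is restricted to $Q$.
\end{lemma}

\begin{proof}
For a subspace $X\subset F^Q$, let $\Phi(X):=\sum_{l\in J}(\dim XB_l-\dim X)$. We have
$(X+X')B_l=XB_l+X'B_l$ and $(X\cap X')B_l\subset XB_l\cap X'B_l$. Therefore
\[
\Phi(X+X')+\Phi(X\cap X')\le\Phi(X)+\Phi(X').
\]
Also $\Phi(vX)=\Phi(X)$ whenever $v$ is a unit, that is, a function with no zero on $Q$.

Choose a nonzero subspace $X\subset U$ which minimizes $\mu:=\Phi(X)/\dim X$. Suppose that
$\Phi(X')\le\mu\dim X'$ and that $v$ is a unit. Since $v^{-1}X'\cap X\subset U$, we have
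$\Phi(X'\cap vX)\ge\mu\dim(X'\cap vX)$. Hence
\[
\Phi(X'+vX)\le\mu\dim X'+\mu\dim X-\mu\dim(X'\cap vX)=\mu\dim(X'+vX).
\]
By induction, $\Phi(X')\le\mu\dim X'$ for every sum $X'$ of spaces $vX$ with $v$ a unit.

Pick $a\in F\setminus P$, which is possible as $b<n$. Then $B_l$ is spanned by the units $1$
and $(x-a)^{2^l}$. Let $X_j$ be the product of $X$ with the first $j$ of the spaces $B_l$,
$l\in J$. It is a sum of spaces $vX$, so
\[
\dim X_{j+1}\le\dim X_j+\Phi(X_j)\le(1+\mu)\dim X_j,\qquad 0\le j<b .
\]
By \eqref{eq:window}, $X_b=F^{\supp X}$. Thus $(1+\mu)^b\ge2$ and $\mu\ge1/(2b)$. Finally,
$\Phi(U)\ge\mu\dim U$.
\end{proof}

\subsection{The deficiency}
For a space $U$ of functions on $F$ and $\lambda>0$, define
\[
\df_\lambda(U):=\max_{Q\subset P}\big(\lambda|Q|-\dim U|_Q\big)\ge0 .
\]
This quantity does not increase when $U$ is enlarged.

\begin{lemma}\label{lem:def}
Let $\lambda\le1/2$ and suppose that $\df_{\lambda/2}(U)=0$. Then every window $J$ contains
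a position $l$ such that
\[
\df_\lambda(UB_l)\le\Big(1-\frac1{4b^2}\Big)\df_\lambda(U).
\]
\end{lemma}

\begin{proof}
Write $\rho(Q):=\dim U|_Q$, $\psi(Q):=\lambda|Q|-\rho(Q)$ and $\Delta:=\max\psi$. We may assume
$\Delta>0$. Put $\eps_l:=\Delta-\df_\lambda(UB_l)\ge0$ and $\sigma:=\sum_{l\in J}\eps_l$. It
suffices to show that $\sigma\ge\Delta/(4b)$, so we may also assume $\sigma<\Delta/2$.

Let $Q_l$ attain $\df_\lambda(UB_l)$. From $\lambda|Q_l|-\dim(UB_l)|_{Q_l}=\Delta-\eps_l$ and
$\psi(Q_l)\le\Delta$ we get
\begin{equation}\label{eq:Ql}
\psi(Q_l)\ge\Delta-\eps_l,\qquad \dim(UB_l)|_{Q_l}-\rho(Q_l)\le\eps_l .
\end{equation}
The function $\rho$ is submodular, so $\psi(Q\cap Q')\ge\psi(Q)+\psi(Q')-\Delta$. Hence
$\psi(\bigcap_lQ_l)\ge\Delta-\sigma>\Delta/2$.

Let $Q$ maximize $\psi$ among the subsets of $\bigcap_lQ_l$. By hypothesis
$\lambda|Q|\le2\rho(Q)$, and so $\rho(Q)\ge\psi(Q)>\Delta/2$. If a subspace $X\subset U|_Q$ has
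support $Q'$, then the maximality of $Q$ gives
\[
\dim X\le\rho(Q)-\rho(Q\setminus Q')\le\lambda|Q'|\le|Q'|/2 .
\]
So Lemma \ref{lem:plunnecke} applies to $U|_Q$. The space $(UB_l)|_Q/U|_Q$ is a quotient of
$(UB_l)|_{Q_l}/U|_{Q_l}$, and has dimension at most $\eps_l$ by \eqref{eq:Ql}. We conclude that
$\sigma\ge\rho(Q)/(2b)\ge\Delta/(4b)$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:sep}}
Take $30b^5$ disjoint windows in $\{0,\dots,k-1\}$ and examine them in turn. In each window we
designate one position $l$, depending only on the earlier windows. We have a \emph{success} if
the digit of $e$ at $l$ is $1$, and we may then use the factor $B_l$. The number of successes
is binomial with parameters $30b^5$ and $1/2$. By Hoeffding's inequality it is at least $7b^5$
with probability at least $1-\exp(-b)$. We show that $7b^5$ successes suffice.

Start with $U=U_0$, for which $\df_{2^{-b}}(U)=0$. Consider successively
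$\lambda=2^{-b+1},\dots,1/2$. For the current $\lambda$, designate the position given by Lemma
\ref{lem:def}, and replace $U$ by $UB_l$ after each success. The number $\df_\lambda(U)$ is a
multiple of $2^{-b}$ and is at most $2^b$. As $(1-1/(4b^2))^{6b^3}<4^{-b}$, it vanishes after
at most $6b^3$ successes, and we pass to the next $\lambda$. After at most $6b^4$ successes in
all, $\dim U|_P\ge|P|/2$.

Since $1\in U$, evaluation at $y$ is a nonzero linear form on $U|_P$. Complete it to a basis
of the dual space made of evaluations at points of $P$. The dual basis provides $u_1\in U$
which is nonzero at $y$ and vanishes at $\dim U|_P-1$ other points. So
$P_1:=\{x\in P:u_1(x)\ne0\}$ contains $y$, and $|P_1|-2\le(|P|-2)/2$.

Repeat the procedure with $P_1$ in place of $P$, using fresh windows. After $b$ rounds and at
most $6b^5$ successes, at most one point $y'\ne y$ remains. One more success, at any position
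$l$, provides the function $(x-y')^{2^l}\in B_l$. The functions found use disjoint sets of
digits of $e$. Their product therefore lies in $U_e$, and it is the required $u$.
\hfill$\square$

\section{Affine groups}\label{sec:aff}

A doubly transitive group is of {\bf affine type} if $I$ can be identified with a vector space
$V$ over a prime field in such a way that the group is $V\rtimes G_0$, with $G_0\le GL(V)$
transitive on the nonzero vectors. For these groups we prove more than Theorem
\ref{thm:repair}. The extra strength is needed in Sec.~\ref{sec:other}.

\begin{prop}\label{prop:aff}
For all $\kappa,\eta\in\,]0,1[$ the following holds when $N$ is large. Let $C$ be a code of
length $N$ and rate at most $1-\kappa$, invariant under a doubly transitive group of affine
type. Then, for all $A\subset I$ and $w\le w_N^3$,
\[
|\Gamma_w(C,A)|\le N^\eta(|A|+1).
\]
\end{prop}

The plan is to find a large space $D$ with $DU_e$ orthogonal to $C$. Multiplication by $U_e$
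then cuts a short word down to a single coordinate. Products of this kind underlie the
error-locating pairs of Pellikaan \cite{Pellikaan}. The extraction of monomials below goes back
to Kasami, Lin and Peterson \cite{KLP}.

\subsection{Odd characteristic}
Suppose that $N$ is odd, and let $\K$ be the algebraic closure of $\F_2$. A translation
invariant subspace of $\K^V$ is spanned by characters of $V$. The group $G_0$ has as many
orbits on the characters as on $V$, so it permutes the nontrivial characters transitively.
Hence $\dim C\le1$ or $\dim C\ge N-1$. The second case is excluded, and Lemma \ref{lem:small}
gives the result. From now on $V=\F_2^m$.

\subsection{A large torus}
\begin{lemma}\label{lem:torus}
For $m$ large, there are a field $F$ of order $2^n$ with $n\ge m/6$, an $\F_2$-linear
identification $V=F^s\oplus V_0$ with $1\le s\le4$, signs $a_1=1$ and $a_2,\dots,a_s=\pm1$, and
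a subgroup $T\le F^*$ of index at most $m$, such that $G_0$ contains the maps
\begin{equation}\label{eq:torus}
(x_1,\dots,x_s,z)\mapsto(t^{a_1}x_1,\dots,t^{a_s}x_s,z),\qquad t\in T .
\end{equation}
\end{lemma}

\begin{proof}
We go through the four cases of Theorem \ref{thm:hering}. If $G_0\le\Gamma L_1(2^m)$, take
$F=V$ and $T=G_0\cap F^*$. Transitivity gives $|G_0|\ge2^m-1$, so $|T|\ge(2^m-1)/m$.

In the other cases $T=F^*$. For $SL_a(r)$, take $|F|=r^{\lfloor a/2\rfloor}$, $s=2$ and
$a_2=-1$. The maps \eqref{eq:torus} have determinant one over $\F_r$. For $Sp_{2a}(r)$, take
$|F|=r^a$, $V=F^2$ and $a_2=-1$. The maps \eqref{eq:torus} preserve the symplectic form
$\mathrm{Tr}_{F/\F_r}(x_1x_2'+x_2x_1')$. For $G_2(r)$, take $F=\F_r$ and the one-parameter
subgroup of a long coroot. The weights of the six-dimensional module are the short roots, so
this subgroup acts with exponents $1,1,-1,-1,0,0$.
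\end{proof}

We now regard $U_e$ as a space of functions on $V$, through the coordinate $x_1$. Let
$C'\subset F^V$ be the $F$-span of $C^\perp$, so that $\dim C'\ge\kappa N$. Put
\[
D_e:=\{\phi\in F^V:\phi\,U_e\subset C'\}.
\]
This space is translation invariant, because $U_e$ and $C'$ are.

\begin{lemma}\label{lem:product}
Let $k:=\lfloor\eta m/8\rfloor$, with $m$ large. For at least a fraction $\kappa/2$ of the
integers $0\le e<2^k$,
\begin{equation}\label{eq:De}
\dim D_e\ge\frac\kappa2\,(16m)^{-4}N^{1-\eta/2}.
\end{equation}
\end{lemma}

\begin{proof}
A function on $V$ is uniquely a sum of terms $x_1^{e_1}\cdots x_s^{e_s}\chi(z)$ with
$0\le e_i<2^n$, one for each exponent vector. Let $\partial_i^{(j)}$ be the Hasse derivative,
which sends $x_i^e$ to $\binom ejx_i^{e-j}$. Translating $x_i$ by $a\in F$ turns $\phi$ into
$\sum_{j<2^n}a^j\partial_i^{(j)}\phi$. The functions $a\mapsto a^j$ are linearly independent, so
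each $\partial_i^{(j)}$ preserves $C'$. By Lucas' theorem, $\partial_i^{(2^l)}$ changes digit $l$
of $e_i$ to $0$ if it is $1$, and kills the term otherwise. These operators commute and have
square zero.

Let $k':=\lceil\log_2(8m)\rceil$, so that $k+k'\le n$ for $m$ large. Let $\cR$ be spanned by the
terms in which
\begin{itemize}
\item the highest $k'$ of the $n$ digits of every $e_i$ vanish, and
\item the lowest $k$ digits of $e_2,\dots,e_s$ vanish.
\end{itemize}
Then $\cR$ is the common kernel of $q:=sk'+(s-1)k$ of the operators $\partial_i^{(2^l)}$, and
$\dim\cR=2^{-q}N$. The kernel of an operator of square zero has at least half the dimension of
the space. Applying this $q$ times within $C'$, we get
\begin{equation}\label{eq:CR}
\dim(C'\cap\cR)\ge2^{-q}\dim C'\ge\kappa\dim\cR .
\end{equation}

The map \eqref{eq:torus} multiplies a term by $t^\omega$, where $\omega:=\sum_ia_ie_i$. On $\cR$
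the integer $\omega$ ranges over an interval of length less than
$s2^{n-k'}\le2^n/(2m)\le|T|$. So different values of $\omega$ give different characters of $T$,
and $C'\cap\cR$ is the direct sum of its parts with given $\omega$. Moreover
$\omega\equiv e_1\pmod{2^k}$ on $\cR$.

Let $\cR_0\subset\cR$ be spanned by the terms with $e_1\equiv0\pmod{2^k}$, and put
$C_e:=\{\phi\in\cR_0:x_1^e\phi\in C'\}$. We have shown that
\[
\cR=\bigoplus_{e<2^k}x_1^e\,\cR_0,\qquad C'\cap\cR=\bigoplus_{e<2^k}x_1^e\,C_e .
\]
By \eqref{eq:CR}, the average of $\dim C_e/\dim\cR_0$ is at least $\kappa$. So this ratio is at
least $\kappa/2$ for a fraction $\kappa/2$ of the $e$. Also
\[
\dim\cR_0=2^{-s(k+k')}N\ge(16m)^{-4}N^{1-\eta/2}.
\]
Finally, let $\phi\in C_e$ and let $e'$ be obtained from $e$ by changing some digits to $0$.
Applying the corresponding operators $\partial_1^{(2^l)}$ to $x_1^e\phi$ shows that
$x_1^{e'}\phi\in C'$. Thus $C_e\subset D_e$.
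\end{proof}

\subsection{Proof of Proposition \ref{prop:aff}}
Write $\Gamma:=\Gamma_w(C,A)$. Take $k$ as in Lemma \ref{lem:product} and
$b:=\lfloor(k/30)^{1/6}\rfloor$. Then $2^b\ge w_N^3\ge w$ for $N$ large.

Choose $g$ uniformly in $G_0$ and, independently, $e$ uniformly among the integers $e<2^k$ which
satisfy \eqref{eq:De}. Say that $y\in\Gamma$ is \emph{separated} if some $u\in U_e$ is nonzero at
$gy$ and vanishes on the rest of $gf_y$.

For $y'\ne y$ the vector $g(y'-y)$ is uniform among the nonzero vectors. So the probability that
another point of $gf_y$ has the same coordinate $x_1$ as $gy$ is at most $w2^{-n}$. Outside this
event we apply Proposition \ref{prop:sep} to $P=x_1(gf_y)$. The probability that $y$ is not
separated is therefore at most
\[
w2^{-n}+\frac2\kappa\exp(-b)\le\frac12
\]
for $N$ large. Fix $g$ and $e$ for which the set $\Gamma'$ of separated points has
$|\Gamma'|\ge|\Gamma|/2$.

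Let $\phi\in D_e$ vanish on $gA$, and let $y\in\Gamma'$, with $u$ as above. Since $u\phi\in C'$ and
$gc_y\in C$,
\[
0=\sum_{v\in gc_y}u(v)\phi(v)=u(gy)\,\phi(gy).
\]
So $\phi$ vanishes on $g\Gamma'$. It follows that $\dim D_e|_{g\Gamma'}\le\dim D_e|_{gA}\le|A|$. By
Lemma \ref{lem:density} and \eqref{eq:De},
\[
|\Gamma|\le\frac{2N|A|}{\dim D_e}\le\frac4\kappa(16m)^4N^{\eta/2}|A|\le N^\eta|A|
\]
for $N$ large. \hfill$\square$

\section{The other doubly transitive groups}\label{sec:other}

In this section we prove Theorem \ref{thm:repair}. Let $C,A,w$ be as in its statement, write
$\Gamma:=\Gamma_w(C,A)$, and suppose that $|\Gamma|>N/4$. We derive a contradiction for $N$ large,
in each case of Theorem \ref{thm:cfsg}. The affine type is settled by Proposition \ref{prop:aff}
with $\eta=\delta/2$. In the other cases $G$ denotes the group listed in Theorem \ref{thm:cfsg}.
For $g\in G$ we are free to replace $A$, $\Gamma$ and the words $c_y$ by their images under $g$.

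\subsection{Groups with only small codes}
If $G$ is the alternating group and $c\in C$ is not constant, then $c+\tau c$ has weight $2$ for a
suitable $3$-cycle $\tau$. So $C$ contains all words of even weight, which the bound on the rate
forbids. Hence $\dim C\le1$.

Let $G$ be $Sz(r)$, ${}^2G_2(r)$ or $PSU_3(r)$. We claim that the $G$-module $\K^I$ has a composition
factor of dimension $N-O(N^{5/6})$. This is stated in Theorem \ref{thm:modular}, except for
$PSU_3(r)$ with $r$ odd. In that case Theorem \ref{thm:modular} gives such a factor $M$ for
$\tilde G:=PGU_3(r)$, in which $G$ is normal of index $1$ or $3$. We must check that $M$ stays
irreducible under $G$.

If it does not, Clifford's theorem gives $M\cong M\otimes\lambda$ for a nontrivial character
$\lambda$ of $\tilde G/G$. Let $g$ be the image of $\mathrm{diag}(\zeta,1,1)$, written in an
orthonormal basis, with $\zeta$ of order $r+1$. It generates $\tilde G/G$, so $\lambda(g)\ne1$. Its
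conjugates correspond to the $r^2(r^2-r+1)$ non-isotropic points, an odd number. By double
transitivity, their sum $z$ acts on $\K^I$ as $\alpha\,\mathrm{Id}+\beta\,\mathbf J$, where
$\mathbf J$ is the all-ones matrix. Applying $z$ to a constant vector gives $\alpha+\beta N=1$.
Since $N=r^3+1$ is even, $\alpha=1$. Thus $z-1$ has rank at most one, and the central element $z$
acts on $M$ as $1$. On $M\otimes\lambda$ it acts as $\lambda(g)$, a contradiction. The claim is
proved.

The rate of $C$ is at most $1-\kappa$, so the large factor does not occur in $C\otimes\K$. Hence
$\dim C=O(N^{5/6})$. In all these cases Lemma \ref{lem:small} gives $|\Gamma|=o(N)$.

\subsection{The group $PSL_2(r)$ with $r$ odd}
We adapt the orthogonality behind the square root bound \cite[Ch.~16]{MS}. Here
$I=\F_r\cup\{\infty\}$. Delete $\infty$ from $A$, from $\Gamma$ and from all words. We obtain a code
$C_0$ on $\F_r$, invariant under the maps $x\mapsto a^2x+b$ with $a\neq0$. We keep the notation
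$A,\Gamma,c_y,f_y$. Now $|\Gamma|\ge r/5$ and $\dim C_0<r-1$.

The space $C_0\otimes\K$ is spanned by additive characters $\chi_\xi(x)=\chi(\xi x)$, with $\xi$ in a
set $\Xi\subset\F_r$ which is stable under multiplication by nonzero squares. By the bound on the
dimension, $\Xi\setminus\{0\}$ lies in a single class modulo squares.

Let $g$ be uniform among the $r(r-1)/2$ maps $x\mapsto ax+b$ for which $-a$ is a non-square. For
$\xi,\xi'\in\Xi$, the sum $\sum_x\chi_\xi(gx)\chi_{\xi'}(x)$ vanishes unless $a\xi+\xi'=0$, and this
forces $\xi=\xi'=0$. So the bilinear form $(c,c')\mapsto|c\cap gc'|\bmod2$ has rank at most $1$ on
$C_0$. Since $f_y+c_y\subset A$, the matrix
\[
\mathbf M_{y,y'}:=|f_y\cap gf_{y'}|\bmod2,\qquad y,y'\in\Gamma,
\]
has rank at most $1+2|A|$.

We now find a large identity matrix inside $\mathbf M$. Let $Z$ be the set of
$y\in\Gamma\cap g\Gamma$ such that $f_y\cap gf_{g^{-1}y}=\{y\}$. Let $\nu$ be the number of pairs
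$(y,y')\in\Gamma^2$ with $f_y\cap gf_{y'}\ne\emptyset$. The image of one point under $g$ is uniform,
and $g$ is determined by the images of two points. Hence, for $r$ large,
\[
\E|Z|\ge\frac{|\Gamma|^2}{r}-\frac{2|\Gamma|^2w^2}{r(r-1)}\ge\frac r{30},
\qquad \E\nu\le\frac{|\Gamma|^2w^2}{r}\le rw^2 .
\]
The matrix $(\mathbf M_{y,g^{-1}y'})_{y,y'\in Z}$ has ones on its diagonal and at most $\nu$ nonzero
entries. If $Z\neq\emptyset$, Tur\'an's theorem gives a principal identity submatrix of size at
least $|Z|^2/(2\nu)$. Therefore $|Z|^2\le2\nu(1+2|A|)$ for every $g$. Taking expectations,
\[
(r/30)^2\le2rw^2(1+2|A|).
\]
This is false for $r$ large, since $w^2|A|=o(r)$.

\subsection{The remaining projective groups}
Let $G=PSL_d(r)$, with $d\ge3$ or $r$ even. Let $I'$ be the complement of a hyperplane, so that
$|I'|=r^{d-1}\ge N/2$. The stabilizer of $I'$ induces on it a doubly transitive group of affine
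type. Indeed this group contains $ASL_{d-1}(r)$ if $d\ge3$, and $AGL_1(r)$ if $d=2$ and $r$ is even.
The code $C(I')$ is invariant under it, and has rate at most $1-\kappa$ by Lemma \ref{lem:density}.
After applying an element of $G$, we may assume that $|\Gamma\cap I'|\ge N/8$.

Each translation $\tau$ of $I'$ is induced by an element of $G$ which fixes the hyperplane pointwise.
So $c_y+\tau c_y\in C(I')$. Put $A':=(A\cup\tau A)\cap I'$. The word $c_y+\tau c_y$ has at most $2w$
points outside $A'$. It contains $y$ provided that $y\in I'\setminus A'$ and $\tau^{-1}y\notin f_y$.
For uniform $\tau$, the last condition fails with probability at most $w/|I'|$. Thus some $\tau$
gives
\[
|\Gamma_{2w}(C(I'),A')|\ge\frac N{16}-2|A|,\qquad |A'|\le2|A| .
\]
This contradicts Proposition \ref{prop:aff} for $C(I')$, with $\eta=\delta/2$.

\subsection{The symplectic groups}
Let $G=Sp_{2d}(2)$, acting on $V=\F_2^{2d}$ and preserving the form $\langle\cdot,\cdot\rangle$. The
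quadratic forms which polarize to it make up an affine space over $V$. We write $Q+v$ for the form
$Q+\langle v,\cdot\rangle$. Its Arf invariant is that of $Q$ plus $Q(v)$. The set $I$ consists of the
forms with a given Arf invariant, and $2^{2d-2}\le N\le2^{2d}$. For the transvection
$\tau_u(a)=a+\langle a,u\rangle u$, a direct computation gives
\begin{equation}\label{eq:transv}
\tau_uQ=Q\ \text{ if }Q(u)=1,\qquad\tau_uQ=Q+u\ \text{ if }Q(u)=0 .
\end{equation}

Choose $t$ with $8w\le2^t\le16w$. For $N$ large, $t<d$. Fix linearly independent and pairwise
orthogonal vectors $u_0,u_1,\dots,u_t$, and put
\[
I':=\{Q\in I:Q(u_0)=1\},\qquad I_0:=\{Q\in I:Q(u_1)=\dots=Q(u_t)=0\}.
\]

We first check that $I'$ is an affine space with a doubly transitive group. On the forms with
$Q(u_0)=1$, the map $Q\mapsto Q+u_0$ changes the Arf invariant and keeps the values at all the $u_j$.
So $I'$ is in bijection with the set of these forms modulo $u_0$, which is an affine space over
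$u_0^\perp/\langle u_0\rangle$. We also obtain
\[
|I'|=2^{2d-2},\qquad|I_0\cap I'|=2^{2d-t-2},\qquad|I_0|\le2^{2d-t}.
\]
The stabilizer of $u_0$ acts on $I'$ by affine maps, and their linear parts make up $Sp_{2d-2}(2)$.
For $v\in u_0^\perp$ and $Q\in I'$, exactly one of $Q(v)$ and $Q(v+u_0)$ vanishes. By
\eqref{eq:transv}, $\tau_v\tau_{v+u_0}$ then acts on $I'$ as the translation by $v$. So the induced
group is doubly transitive of affine type, and Proposition \ref{prop:aff} applies to $C(I')$.

Next we move many short words into $I'$. Let $g$ be uniform in $G$ and let $y\in\Gamma$. By double
transitivity, the probability that $gy\in I_0\cap I'$, while no other point of $gf_y$ lies in $I_0$,
is at least
\[
\frac{|I_0\cap I'|}N\Big(1-w\frac{|I_0|}N\Big)\ge2^{-t-2}(1-4w2^{-t})\ge2^{-t-3}.
\]
After applying a suitable $g$, we may therefore assume that
\[
\Gamma':=\{y\in\Gamma\cap I':f_y\cap I_0=\{y\}\}\qquad\text{has}\qquad
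|\Gamma'|\ge\frac N{512\,w}.
\]

Let $\Theta:=\prod_{j=1}^t(1+\tau_{u_j})$. This linear operator on $\F_2^I$ preserves $C$. By
\eqref{eq:transv}, it kills the word $\{Q\}$ if $Q\notin I_0$. If $Q\in I_0$, it sends $\{Q\}$ to the
coset $Q+\mathrm{span}(u_1,\dots,u_t)$. So, for $y\in\Gamma'$, the word $\Theta f_y$ has weight $2^t$,
contains $y$, and lies in $I'$.

We have $\Theta f_y\in C+\Theta\,\F_2^A$. Hence the words $\Theta f_y$, $y\in\Gamma'$, span a space of
dimension at most $|A|$ modulo $C$. Choose at most $|A|$ of them which span it, and let $A'\subset I'$
be their union. Then $|A'|\le16w|A|$. Each $\Theta f_y$ is the sum of a word contained in $A'$ and a
codeword, and this codeword must lie in $C(I')$. Therefore
\[
\Gamma'\setminus A'\subset\Gamma_{2^t}(C(I'),A').
\]
Proposition \ref{prop:aff}, with $\eta=\delta/2$, now gives
\[
\frac N{512\,w}\le16w|A|+N^{\delta/2}(16w|A|+1).
\]
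This is false for $N$ large, since $|A|\le N^{1-\delta}$ and $w=N^{o(1)}$. All cases have been
excluded, and Theorem \ref{thm:repair} is proved. \hfill$\square$

\appendix

\section{Thresholds and groups}

We state here the results which were used without proof.

\subsection{Sharp thresholds}
\begin{theorem}[\cite{FK,Talagrand}]\label{thm:FK}
There is a universal $c_0>0$ with the following property. Let $\cE$ be an increasing family of
subsets of an $n$-element set, invariant under a transitive group. Let $\mu(p)$ be its probability
when elements are chosen independently with probability $p$. Then
$\mu'(p)\ge c_0\,\mu(p)(1-\mu(p))\log n$ for $0<p<1$.
\end{theorem}

\subsection{Doubly transitive groups}
In the statements below $r$ is a prime power. The first two rest on the classification of the finite
simple groups.

\begin{theorem}[\cite{Cameron}, {\cite[\S7.7]{DM}}]\label{thm:cfsg}
A doubly transitive group of sufficiently large degree $N$ is of affine type, or contains one of the
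following doubly transitive groups:
\begin{enumerate}
\item the alternating group of degree $N$;
\item $PSL_d(r)$, $d\ge2$, acting on the points of projective space;
\item $Sp_{2d}(2)$, acting on the quadratic forms with given polarization and Arf invariant;
\item $PSU_3(r)$ with $N=r^3+1$, the Suzuki group $Sz(r)$ with $N=r^2+1$, or the Ree group
${}^2G_2(r)$ with $N=r^3+1$.
\end{enumerate}
\end{theorem}

\begin{theorem}[\cite{Hering}, {\cite[Appendix 1]{Liebeck}}]\label{thm:hering}
Let $G_0\le GL_m(2)$ be transitive on the nonzero vectors, with $m$ sufficiently large. Then either
$G_0\le\Gamma L_1(2^m)$, or $G_0$ contains one of the following groups in its natural representation:
$SL_a(r)$ with $a\ge2$ and $r^a=2^m$; $Sp_{2a}(r)$ with $r^{2a}=2^m$; $G_2(r)$ with $r^6=2^m$.
\end{theorem}

\subsection{Permutation modules}
Recall that $\K$ is the algebraic closure of $\F_2$. The study of the modules $\K^I$ for doubly
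transitive groups goes back to Mortimer \cite{Mortimer}, among others.

\begin{theorem}\label{thm:modular}
For $r$ large, the composition factors of $\K^I$ are as follows.
\begin{enumerate}
\item For $Sz(r)$, and for $PSU_3(r)$ with $r$ even: the trivial module and the Steinberg module, of
dimension $N-1$ \cite{Steinberg}.
\item For ${}^2G_2(r)$: the trivial module twice, a module of dimension $r^2-r$ twice, two modules of
dimension $\frac12(r-1)\sqrt{r/3}\,(r+1-\sqrt{3r})$, and one further module \cite{LM}.
\item For $PGU_3(r)$ with $r$ odd: the trivial module twice, a module of dimension $r^2-r$ once or
twice, and one further module \cite{Hiss}.
\end{enumerate}
In each case one factor has dimension $N-O(N^{5/6})$.
\end{theorem}

\end{document}
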